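# Renormalized energy and regularity of Ginzburg–Landau vortices on Kähler manifolds

Claude

*Autonomous unpublished manuscript*

**Abstract.** We study the Ginzburg–Landau energy of sections of a holomorphic line bundle over a compact Kähler manifold of real dimension $n\ge4$. To leading order the vortex set minimizes area, and every effective divisor of the right class does so, however singular it is. We compute the next order $\Gamma$-limit, with no regularity or nondegeneracy assumption. It is an explicit renormalized energy, finite exactly on reduced divisors. This extends the theorem of Bethuel, Brezis and Hélein to Kähler manifolds of every dimension. When the linear system has no base points, the selected divisor has terminal singularities. It is smooth if $n\le6$, and its singular set has dimension at most $n-8$ in general. This bound is attained.

## 1. Introduction

In two dimensions, minimizers of the Ginzburg–Landau energy are described by the theory of Bethuel, Brezis and Hélein [BBH]; see [IJ] for closed surfaces. If the topology imposes a total degree $d>0$, the least energy is $\pi d|\log\varepsilon|+\min W+d\gamma+o(1)$. The leading term does not see the positions of the vortices. It is the renormalized energy $W$ that locates them and forces each of them to have degree one.

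In dimension $n\ge3$, vortices concentrate on an area-minimizing current of codimension two [Ri, LR, JS, ABO, CDO]. These results determine the energy up to $o(|\log\varepsilon|)$. They leave open the questions that $W$ answers in the plane. What is the next term of the energy? Which area minimizer is selected when there are many? Can the selected one have multiplicity or singularities?

The expansions up to $o(1)$ known to us concern a single smooth limiting set. Contreras and Jerrard [CJ] treat filaments that cluster along a segment. Román, Sandier and Serfaty [RSS] treat the magnetic model near a unique nondegenerate curve. Badran [Ba] computes a renormalized energy in every dimension, for other relaxations of the Dirichlet energy and a prescribed $C^{1,1}$ singular set. For the self-dual model, Li and Orriols [LO] study the next order near a smooth submanifold with multiplicity.

We answer the three questions on Kähler manifolds. There the leading order problem is as degenerate as on a surface, and its solutions include singular and multiple ones.

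### 1.1. The model

Let $(M,\omega)$ be a compact connected Kähler manifold of complex dimension $m\ge2$, and let $n=2m$. Let $L\to M$ be a holomorphic line bundle with a smooth Hermitian metric. We denote by $D$ its Chern connection and by $\Theta$ its real curvature form, so that $[\Theta]=2\pi c_1(L)$. The energy of a section $u\in H^1(M,L)$ is
$$E_\varepsilon(u)=\int_M\frac12|Du|^2+\frac1{4\varepsilon^2}(1-|u|^2)^2 .$$
With $\langle\cdot,\cdot\rangle$ the real scalar product, its current and vorticity are
$$j(u)=\langle Du,iu\rangle,\qquad J(u)=\tfrac12\,(dj(u)+\Theta).$$
Let $\Omega=\omega^{m-1}/(m-1)!$, and define the trace of a $2$-form by $(\Lambda\beta)\,\mathrm{vol}=\beta\wedge\Omega$. Since $\Omega$ is closed, every section satisfies
$$\int_MJ(u)\wedge\Omega=\pi V,\qquad V:=\frac1{2\pi}\int_M\Lambda\Theta. \tag{1.1}$$
We assume that $V>0$. By Wirtinger's inequality, an integral cycle dual to $c_1(L)$ has area at least $V$. All effective divisors in this class have area exactly $V$.

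### 1.2. The renormalized energy

A smooth section $s\not\equiv0$ is *admissible* if $(D-i\eta)^{0,1}s=0$ for some real harmonic $1$-form $\eta$. This form is determined by $s$. It defines a holomorphic structure $L_\eta$ on $L$, for which $s$ is holomorphic. If $b_1(M)=0$, the admissible sections are simply the nonzero holomorphic ones.

We write $Z=Z(s)$ for the zero divisor, and $|\partial s|=|(D-i\eta)s|/\sqrt2$, so that $|\partial z|=1$ on $\mathbb C$. Integrals of functions over $Z$ are taken with respect to area, with multiplicity.

**Definition 1.1.** The renormalized energy of an admissible section is
$$W(s)=-\pi\int_{Z}\log|\partial s|+\frac12\int_M\log|s|\,\Lambda\Theta+\frac12\int_M|\eta|^2. \tag{1.2}$$

By (1.1), $W(cs)=W(s)$ for $c\in\mathbb C^*$. If $Z$ has a multiple component, then $W(s)=+\infty$. Otherwise $Z$ is called *reduced*, and we will see that $W(s)$ is finite. For $s=\prod(z-a_i)$ on $\mathbb C$, the first term is the usual interaction $-\pi\sum_{i\ne j}\log|a_i-a_j|$.

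### 1.3. Main results

Throughout, $\gamma$ is the core energy constant of [BBH].

**Theorem 1.2.**

*(i) Assume that $E_\varepsilon(u_\varepsilon)\le\pi V|\log\varepsilon|+C$ along a sequence $\varepsilon\to0$. Then there are an admissible section $s$ with reduced divisor $Z$ and a function $\theta\in H^1(M,\mathbb R)$ such that, along a subsequence,*
$$u_\varepsilon\to e^{i\theta}\frac{s}{|s|}\ \text{ in }L^2,\qquad J(u_\varepsilon)\to\pi[Z]\ \text{ as currents}, \tag{1.3}$$
$$\liminf_{\varepsilon\to0}\big(E_\varepsilon(u_\varepsilon)-\pi V|\log\varepsilon|\big)\ge W(s)+\frac12\int_M|d\theta|^2+\gamma V. \tag{1.4}$$

*(ii) For every such $s$ and $\theta$, there are sections satisfying (1.3) for which $E_\varepsilon(u_\varepsilon)-\pi V|\log\varepsilon|$ converges to the right-hand side of (1.4).*

*(iii) If the class $c_1(L)\in H^2(M,\mathbb Z)$ contains a reduced effective divisor, then $W$ attains its minimum and*
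$$\min E_\varepsilon=\pi V|\log\varepsilon|+\min W+\gamma V+o(1).$$
*Minimizers of $E_\varepsilon$ converge along subsequences to $s/|s|$, where $s$ minimizes $W$. If the class contains no such divisor, then $\min E_\varepsilon-\pi V|\log\varepsilon|\to+\infty$.*

In the first case of (iii), the vortex set thus has multiplicity one. The renormalized energy also removes most singularities.

**Theorem 1.3.** *Let $s$ minimize $W$, and assume that the linear system of $Z=Z(s)$ has no base points. Then $Z$ is normal, its singularities are terminal, and $\operatorname{Sing}Z$ has complex codimension at least $4$ in $M$. In particular, $Z$ is smooth if $n\le6$, and $\dim_{\mathbb R}\operatorname{Sing}Z\le n-8$ otherwise.*

The hypothesis holds if $b_1(M)=0$ and $L$ is globally generated. It also holds if $L$ is a high power of an ample bundle. Some hypothesis is needed, since a class may contain a single effective divisor, and this divisor may be singular.

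**Theorem 1.4.** *Let $m\ge4$, let $M=\mathbb P^4\times\mathbb P^{m-4}$, and let $L$ be the pull-back of $\mathcal O_{\mathbb P^4}(2)$. There is a Hermitian metric on $L$ for which $W$ has a unique minimizer up to scalars, and the singular set of its divisor has real dimension exactly $n-8$.*

For example, a pair of lines in $\mathbb P^2$ minimizes area, but it is never a limit of minimizers of $E_\varepsilon$. In the self-dual model, by contrast, every effective divisor is the zero set of a minimizer for small $\varepsilon$ [Br].

The closest result to Theorems 1.3 and 1.4 is due to Liu and Zhao [LZ]. They prove that entire minimizers in $\mathbb R^4$ with natural energy growth are constants or planar vortices. One step of their proof is that smoothing a node lowers the energy. They also construct a minimizer in $\mathbb R^8$ asymptotic to the complex quadric cone. Our theorems cover arbitrary holomorphic singularities and show that eight is the exact threshold in the Kähler setting.

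We do not treat entire solutions, general Riemannian metrics, or the model in which the connection varies.

### 1.4. Method of proof

As in [CJ, RSS], the lower bound comes from integrating planar estimates over slices. As in [RSS], we subtract $|\log\varepsilon|$ times the vorticity on each slice. We cannot use slices normal to the limit, which is singular. Instead we write $\Omega$ as a positive combination of forms attached to local foliations by holomorphic discs. Almost every disc avoids $\operatorname{Sing}Z$, so Fatou's lemma replaces any analysis of the singular set.

This requires a weighted lower bound with bounded error on every slice, whatever the number of vortices. Related bounds follow from ball constructions [JS, SS2]. Ours rests on the representation of the Coulomb energy by charges in balls, due to Fefferman and de la Llave [FL], and on the inequality $d^2\ge d$ for integers.

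For Theorem 1.3 we move $Z$ in a pencil. Up to a constant, the Laplacian of $W$ along the pencil is at most minus the Dirichlet energy of the normal speed. At a minimum this energy must be finite, which restricts the singularities.

### 1.5. Plan of the paper

Section 2 collects known results and constructs the slices. Section 3 studies $W$ and proves Theorems 1.3 and 1.4. Section 4 contains the planar estimates. Section 5 assembles them and proves Theorem 1.2, using the upper bound of Section 6.

## 2. Preliminaries

### 2.1. Forms and divisors

We refer to [De] for this subsection. Let $d^c=i(\bar\partial-\partial)$, so that $\Lambda dd^c=\Delta=\operatorname{div}\nabla$. Let $s$ be admissible and let $v=\log|s|$. Locally $v$ is plurisubharmonic up to a smooth function. Hence $v\in L^q$ for all $q<\infty$, and $dv\in L^q$ for all $q<2$. We have
$$j(s/|s|)=d^cv+\eta,\qquad |dv|=\frac{|\partial s|}{|s|},\qquad dd^cv=2\pi[Z]-\Theta. \tag{2.1}$$
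The form $d^cv=\pm d^*(v\omega)$ is coexact. If $s_k\to s\ne0$ in $H^0(L_\eta)$, then $\log|s_k|\to\log|s|$ in $L^1$. By (2.1), the area measures of $Z(s_k)$ then converge weakly to that of $Z(s)$.

Every effective divisor $Z$ in the class $c_1(L)$ is the divisor of an admissible section. Indeed, $\mathcal O(Z)\otimes L^{-1}$ is topologically trivial, so $\mathcal O(Z)\simeq L_\eta$ for some harmonic $\eta$ by Hodge theory.

### 2.2. Known energy estimates

We fix an exponent $p\in(1,\frac n{n-1})$ for the rest of the paper.

**Theorem A** ([CDO, Theorem C]). *If $E_\varepsilon(u_\varepsilon)\le C|\log\varepsilon|$, then along a subsequence $J(u_\varepsilon)\to\pi S$ in $W^{-1,p}$. Here $S$ is an integer rectifiable $(n-2)$-cycle dual to $c_1(L)$, of mass at most $\liminf E_\varepsilon(u_\varepsilon)/(\pi|\log\varepsilon|)$.*

For complex-valued maps on planar domains, we use the same notation with $D=\nabla$ and $\Theta=0$. The unit disc is $\mathbb D$, and the flat norm is the norm dual to $C_c^{0,1}$.

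**Theorem B.**

(a) ([SS1, Theorems 4.1 and 6.1].) *If $E_\varepsilon(u_\varepsilon,\mathbb D)\le C|\log\varepsilon|$, there are points $x_i^\varepsilon$ and nonzero integers $d_i^\varepsilon$, with $\sum|d_i^\varepsilon|$ bounded, such that $J(u_\varepsilon)-\pi\sum d_i^\varepsilon\delta_{x_i^\varepsilon}$ has flat norm $O(|\log\varepsilon|^{-2})$.*

(b) (The first order $\Gamma$-convergence theorem of [AP].) *Assume that $J(u_\varepsilon)\to\pi d\,\delta_a$ in the flat norm of $B_r(a)$, with $d\ge1$ an integer. Then $\liminf\,[E_\varepsilon(u_\varepsilon,B_r(a))-\pi d\log(r/\varepsilon)]$ is at least $\gamma$ if $d=1$, and is $+\infty$ if $d\ge2$.*

(c) (Truncation of the radial vortex; see [SS1, Proposition 3.11].) *For each $\delta>0$ there are $R\ge1$ and a Lipschitz function $F:[0,\infty)\to[0,1]$, smooth on $[0,R]$, with $F(0)=0$ and $F=1$ on $[R,\infty)$, such that*
$$\pi\int_0^RG(t)\frac{dt}t\le\pi\log R+\gamma+\delta,\qquad G:=F^2+t^2F'^2+\tfrac12t^2(1-F^2)^2 .$$

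### 2.3. Slicing coordinates

In a holomorphic chart $U_\alpha=\mathbb D\times U'_\alpha$ with coordinates $(z_1,z')$, let $dx$ be the Euclidean volume form, and let $\Omega_\alpha$ be the Euclidean volume form in the variables $z'$. The discs $\mathbb D\times\{z'\}$ are the *slices*.

**Lemma 2.1.** *There are finitely many such charts, with $U'_\alpha$ a ball and with coordinates extending beyond $\overline U_\alpha$, and there are $\psi_\alpha\in C_c^\infty(U_\alpha)$, such that*
$$\Omega=\sum_\alpha\phi_\alpha\Omega_\alpha,\qquad\phi_\alpha=\psi_\alpha^2 .$$

*Proof.* In local coordinates, a real $(m-1,m-1)$-form $\Omega'$ corresponds to the Hermitian form $\xi\mapsto\frac i2\xi\wedge\bar\xi\wedge\Omega'/dx$ on $(1,0)$-covectors. The form $\Omega$ is positive definite. Each constant nonnegative form of rank one is a positive multiple of $\Omega_\alpha$ in suitable linear coordinates.

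Choose a basis of the Hermitian forms made of nonnegative forms of rank one. Its sum is positive definite. After a linear change, we may assume that this sum equals $\Omega$ at a given point. Near that point, $\Omega$ has smooth positive coefficients in this basis. We conclude with a fine partition of unity of the form $\sum\chi_k^2=1$. ∎

For a real $1$-form $b$, let $b_\alpha$ denote its restriction to the slices, with the Euclidean norm. Lemma 2.1 and $d\Omega=0$ give
$$|b|^2\,\mathrm{vol}=\sum_\alpha\phi_\alpha|b_\alpha|^2dx,\qquad\sum_\alpha d\phi_\alpha\wedge\Omega_\alpha=0. \tag{2.2}$$
The first identity also holds for $L$-valued forms.

## 3. Minimizers of the renormalized energy

### 3.1. Variation along a pencil

Let $s$ be admissible with reduced divisor $Z$, and assume that $L_\eta$ has no base points. We keep $\eta$ fixed, so the last term of (1.2) is constant, and we write $L$ for $L_\eta$.

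Call $\sigma\in H^0(L)$ *general* if its divisor is reduced, smooth, and shares no component with $Z$. Such sections are dense by Bertini's theorem. Fix one, and let $s_w=s+w\sigma$ and $Z_w=Z(s_w)$ for $w\in\mathbb C$. The singular members form a proper analytic subset of the pencil, so there are finitely many. Hence $\partial s_w$ does not vanish on $Z_w$ for $0<|w|<w_0$. We set
$$g=\frac{|\sigma|}{|\partial s_w|}\ \text{ on }Z_w,\qquad I(w)=\int_{Z_w}|\nabla g|^2,$$
where the gradient is tangential.

**Proposition 3.1.** *For small $w\ne0$,*
$$\Delta_wW(s_w)\le C-I(w),\qquad\int_{Z_w}g^2\le C+I(w). \tag{3.1}$$
*Moreover, the mean of $W(s_w)$ on $\{|w|=r\}$ tends to $W(s)$ as $r\to0$.*

*Proof.* **Step 1.** *Integration along the fibers.* For smooth $b$, the function $\Phi_b(w)=\int_Mb\log|s_w|$ is continuous. Away from $\{\sigma=0\}$, the $Z_w$ are the level sets of $-s/\sigma$, whose Jacobian is $g^{-2}$. The coarea formula gives, for $w\ne0$,
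$$\Delta_w\Phi_b=2\pi\int_{Z_w}b\,g^2. \tag{3.2}$$

On the manifold $\mathcal X=\{(x,w):0<|w|<w_0,\ s_w(x)=0\}$, define for $\tau\ge0$
$$\ell_\tau=\tfrac12\log(|\partial s_w|^2+\tau),\qquad\Psi_\tau(w)=\int_{Z_w}\ell_\tau .$$
The pair $(\partial s_w,\sqrt\tau)$ is a nonvanishing holomorphic section of the pull-back to $\mathcal X$ of the fixed Hermitian bundle $(T^{*}M^{1,0}\otimes L)\oplus\mathbb C$. Therefore
$$dd^c\ell_\tau\ge-C\omega\quad\text{on }\mathcal X, \tag{3.3}$$
with $C$ independent of $\tau$.

The projection to $w$ is a proper submersion and $\Omega$ is closed. Thus $dd^c\Psi_\tau$ is the fiber integral of $dd^c\ell_\tau\wedge\Omega$. Away from $\{\sigma=0\}$, which is a null set in each fiber, $\mathcal X$ is an open subset of $M$. The coarea formula then gives
$$\Delta_w\Psi_\tau=\int_{Z_w}g^2\,\Delta_M\ell_\tau . \tag{3.4}$$

**Step 2.** *The Dirichlet energy of $g$.* Applying (3.3) in the normal direction gives $\Delta_M\ell_0\ge\Delta_{Z_w}\ell_0-C$. On $Z_w\setminus\{\sigma=0\}$, (2.1) shows that $\Delta_{Z_w}\log g=-\Delta_{Z_w}\ell_0+O(1)$. Hence
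$$\Delta_{Z_w}(g^2)=4|\nabla g|^2-2g^2\Delta_{Z_w}\ell_0+O(g^2).$$
The function $g^2$ is smooth on $Z_w$, so the left-hand side has integral zero. With (3.2) and (3.4), we obtain
$$\Delta_wW(s_w)\le-2\pi I(w)+C\int_{Z_w}g^2. \tag{3.5}$$

**Step 3.** *Absorption of the last term.* Let $h=(g-K)_+$. For small $w$, the set $\{h>0\}$ lies in $\{|\partial s|\le C/K\}$. Since $Z$ is reduced, $Z\cap\{\partial s=0\}$ has zero area. By weak convergence of the area measures, for any $\delta>0$ we can choose $K$ so that $\{h>0\}\subset Z_w$ has area at most $\delta$ for all small $w$.

The $Z_w$ are minimal in $M$. They therefore have uniformly bounded mean curvature in a fixed isometric embedding of $M$ into Euclidean space. The Michael–Simon inequality [MS] reads $\|\zeta\|_{k/(k-1)}\le C\int(|\nabla\zeta|+|\zeta|)$, with $k=n-2$. Applying it to $\zeta=h^2$ and using Hölder's inequality, we get
$$\int_{Z_w}h^2\le C\delta^{1/k}\int_{Z_w}\big(|\nabla g|^2+h^2\big).$$
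For small $\delta$, it follows that $\int_{Z_w}g^2\le C\delta^{1/k}I(w)+2K^2V$. Together with (3.5), this proves (3.1).

**Step 4.** *The central fiber.* By (3.2)–(3.4), there is $C$ independent of $\tau$ such that $\Psi_\tau+C\Phi_1$ is subharmonic in the punctured disc. For $\tau>0$ it is continuous at $0$, so it is subharmonic in the whole disc. The same holds for the decreasing limit $\Psi_0+C\Phi_1$. The circular means of a subharmonic function converge to its value at the center. Since $\Phi_1$ and $\Phi_{\Lambda\Theta}$ are continuous, the last assertion follows. ∎

### 3.2. Proof of Theorem 1.3

The linear system has smooth members. Hence $W(s)<\infty$ and $Z$ is reduced.

**Step 1.** *The normal speed has finite energy.* Suppose that $I(w)\to\infty$ as $w\to0$. By (3.1), the mean of $W(s_w)$ on $\{|w|=r\}$ is then a strictly concave function of $\log r$ for small $r$. It has the finite limit $W(s)$ as $\log r\to-\infty$, so it is strictly decreasing. This contradicts minimality.

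There is therefore a sequence $w_k\to0$ such that
$$\sup_k\int_{Z_{w_k}}\big(|\nabla g|^2+g^2\big)<\infty. \tag{3.6}$$
Near regular points, $Z_w$ converges smoothly to $Z$. By Fatou's lemma, $g=|\sigma|/|\partial s|$ satisfies
$$\int_{Z\setminus\operatorname{Sing}Z}\big(|\nabla g|^2+g^2\big)<\infty. \tag{3.7}$$
We may choose $\sigma$ to be nonzero at any given point.

**Step 2.** *Dimension of the singular set.* Suppose that a component $\Sigma$ of $\operatorname{Sing}Z$ has complex codimension $c\in\{2,3\}$ in $M$. Near a smooth point $x_0$ of $\Sigma$, choose coordinates in which $\Sigma=\{Pz=0\}$, where $P$ is the projection onto the first $c$ coordinates. Let $\varrho=|Pz|$, and choose $\sigma(x_0)\ne0$. Since $\partial s=0$ on $\Sigma$, we have $g\ge(C\varrho)^{-1}$ on $Z$ near $x_0$. We claim that
$$\int_{Z\cap B}\varrho^{2-2c}<\infty \tag{3.8}$$
for a small ball $B$ around $x_0$. For $c=2$ this follows from (3.7).

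For $c=3$ we use the Euclidean metric of the chart, for which $Z_w$ is also minimal. The trace of $P$ on a real subspace of codimension two is at least $4$. So the vector field $X=Pz/(\varrho^2+\delta)$ satisfies $\operatorname{div}_{Z_w}X\ge2/(\varrho^2+\delta)$. For compactly supported Lipschitz $\zeta$, we have $\int_{Z_w}\operatorname{div}_{Z_w}(\zeta^2X)=0$. The Cauchy–Schwarz inequality and the limit $\delta\to0$ give
$$\int_{Z_w}\zeta^2\varrho^{-2}\le\int_{Z_w}|\nabla\zeta|^2 .$$
Take $w=w_k$, and let $\zeta$ be $g$ times a cutoff. Then (3.6) and Fatou's lemma prove (3.8).

By (3.8), the area of $Z\cap B\cap\{\varrho<r\}$ is $o(r^{2c-2})$. However, $B$ contains at least $C^{-1}r^{-2(m-c)}$ disjoint balls of radius $r$ centered on $\Sigma$. By Lelong's monotonicity formula, $Z$ has area at least $C^{-1}r^{2m-2}$ in each of them. This is a contradiction.

Thus $\operatorname{Sing}Z$ has codimension at least $4$ in $M$. In particular $Z$ is a hypersurface that is smooth in codimension one, so it is normal.

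**Step 3.** *The singularities are terminal.* Let $f$ be a local equation of $Z$. The residue $\vartheta$ of $dz_1\wedge\dots\wedge dz_m/f$ generates $K_Z$. The measure $|\vartheta\wedge\bar\vartheta|$ is comparable to $|\partial s|^{-2}$ times area. Let $\mu:\tilde Z\to Z$ be a resolution which is an isomorphism over the regular part. By definition, we must show that $\mu^*\vartheta$ has order $a\ge1$ along every exceptional divisor.

Near a general point, such a divisor is $\{y_1=0\}$. Choose $\sigma$ nonzero at the image of this point. Since the divisor is mapped into $\operatorname{Sing}Z$, the function $\log g\circ\mu$ equals $-b\log|y_1|$ plus a smooth function, with $b\ge1$. As $\mu$ is Lipschitz, $|\nabla\log g|\circ\mu\ge(C|y_1|)^{-1}$. Then (3.7) shows that $|y_1|^{2a-2}$ is integrable. Hence $a\ge1$. ∎

### 3.3. Proof of Theorem 1.4

For product metrics, the holomorphic sections are pulled back from $\mathbb P^4$, and $W$ is multiplied by the volume of $\mathbb P^{m-4}$. It is therefore enough to treat $M=\mathbb P^4$. We start from the Fubini–Study metrics. Let $s_0=X_1^2+\dots+X_4^2$. Its divisor $Z_0$ is irreducible and has one singular point.

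**Step 1.** *The functions $W(s)$ and $\int_{Z(s)}\varphi$, for smooth $\varphi$, are of class $C^2$ near $s_0$.* Completing the square, we find affine coordinates $z$, depending smoothly on $s$, in which $s=\sum z_j^2-c(s)$. Decompose the integrals with a dyadic partition of unity around $z=0$. The part away from the origin is smooth in $s$.

In the piece where $|z|\sim r$, substitute $z=r\zeta$. The function $\sum\zeta_j^2$ has no critical point where $|\zeta|\sim1$. So this piece has the form $r^6A_r(c(s)/r^2,s)$, where $A_r$ and its first two derivatives are $O(1+|\log r|)$. Its $C^2$ norm in $s$ is $O(r^2(1+|\log r|))$, which is summable over dyadic $r$.

**Step 2.** *Choice of the metric.* Multiplying the norm on $L$ by $e^{-\varphi}$ changes $\Theta$ into $\Theta+dd^c\varphi$. By (2.1), the renormalized energy becomes, up to an additive constant,
$$W_\varphi(s)=W(s)+2\pi\int_{Z(s)}\varphi .$$
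Parametrize the divisors near $Z_0$ by $s_0+\sigma$, with $\sigma$ in a complement $\mathcal H$ of $\mathbb Cs_0$. The form $B(\sigma,\sigma')=\int_{Z_0}\langle\sigma,\sigma'\rangle$ is positive definite on $\mathcal H$. Since $s_0=-\sigma$ on $Z(s_0+\sigma)$, Step 1 gives
$$\int_{Z(s_0+\sigma)}\langle s_0,\sigma'\rangle=-B(\sigma,\sigma')+O(\|\sigma\|^2),\qquad\int_{Z(s_0+\sigma)}|s_0|^2=(1+o(1))B(\sigma,\sigma).$$

We can thus choose $\sigma'$ so that $\varphi_1=\langle s_0,\sigma'\rangle$ makes $s_0$ a critical point of $W_{\varphi_1}$. Then $W_{\varphi_1}(s_0+\sigma)\ge W_{\varphi_1}(s_0)-C\|\sigma\|^2$. Let $\varphi=\varphi_1+K|s_0|^2$. For large $K$, the divisor $Z_0$ is the unique minimizer of $W_\varphi$ in a neighborhood that does not depend on $K$.

Outside this neighborhood, $\int_Z|s_0|^2$ is bounded below by a positive constant, by compactness. The function $W_{\varphi_1}$ is bounded below on the whole linear system. So $Z_0$ is the unique global minimizer for large $K$. ∎

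## 4. Lower bounds on slices

Let $\kappa\ge\kappa_0>0$ be smooth on $\overline{\mathbb D}$. For $u\in H^1(\mathbb D,\mathbb C)$ and a weight $\phi$, set
$$\mathcal F_\varepsilon(u,\phi)=\int_{\mathbb D}\phi\Big(\frac12|\nabla u|^2+\frac{\kappa^2}{4\varepsilon^2}(1-|u|^2)^2-|\log\varepsilon|\,J(u)\Big).$$

### 4.1. A lower bound with bounded error

**Proposition 4.1.** *Let $\psi\in C_c^2(\mathbb D)$. If $\varepsilon<\varepsilon_0$ and $|u|\le1$, then*
$$\mathcal F_\varepsilon(u,\psi^2)\ge-C\big(1+\|j(u)\|_p^p+\varepsilon^{1/2}E_\varepsilon(u,\mathbb D)\big).$$
*The constants $C,\varepsilon_0$ depend only on $p$, $\kappa_0$, $\|\psi\|_{C^2}$ and $\operatorname{dist}(\operatorname{supp}\psi,\partial\mathbb D)$.*

*Proof.* We may assume that $|\psi|\le1$. Fix $r_0\le\frac12$ smaller than the distance above. Let $K\ge4$ be a constant to be chosen, and let $d\nu=r^{-3}dx\,dr$ on $\mathbb R^2\times(K\varepsilon,r_0)$. We write $[h]_{x,r}$ for the mean of $h$ on $\partial B_r(x)$. Until Step 4, constants do not depend on $K$.

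**Step 1.** *Circulation on circles.* For a vector field $b\in L^2(\mathbb R^2)$, let $Tb(x,r)$ be its circulation on $\partial B_r(x)$, divided by $2\pi$. Thus $Tb(\cdot,r)=\frac1{2\pi}\mathbf 1_{B_r}*\operatorname{curl}b$. Its Fourier transform is bounded by $r|\mathrm J_1(r|\xi|)|\,|\hat b(\xi)|$, where $\mathrm J_1$ is the Bessel function. Since $\int_0^\infty\mathrm J_1(t)^2\,dt/t=\frac12$, we obtain
$$\|Tb\|_{L^2(\nu)}^2\le\tfrac12\|b\|_2^2 . \tag{4.1}$$

**Step 2.** *Integrality.* Set
$$\rho=|u|,\qquad\bar\rho=\max(\rho,\tfrac12),\qquad k=\frac{j(u)}{\bar\rho^2},\qquad e=|\nabla\rho|^2+\frac{(1-\rho^2)^2}{\varepsilon^2}.$$
For $x\in\operatorname{supp}\psi$, define
$$X=Tk,\qquad y=\mathbf 1_{\{X\ge1\}},\qquad Q=\int_{\partial B_r(x)}e,\qquad\lambda=r+(\varepsilon/r)^{1/2}\le1 .$$
If $\rho>\frac12$ on the circle, then $X$ is the degree of $u$, hence an integer. Otherwise $\varepsilon Q\ge C^{-1}$. Indeed, either $\rho\le\frac34$ on the whole circle, whose length exceeds $\varepsilon$, or $\rho$ passes from $\frac12$ to $\frac34$ and we use $e\ge2\varepsilon^{-1}(1-\rho^2)|\nabla\rho|$. Checking the cases $X\le0$, $0<X<1$ and $X\ge1$, we find that $\nu$-almost everywhere
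$$(2X-1-\lambda)\,y\ge(1-\lambda)X-C\varepsilon Q. \tag{4.2}$$

**Step 3.** *Duality.* Let $Y=2T^*(\psi y)$, which is supported in $\mathbb D$. By (4.1), $\frac12\|Y\|_2^2\le\int\psi^2y\,d\nu$. We have $\bar\rho^2|k|^2\le|\nabla u|^2-|\nabla\rho|^2$ and $\bar\rho^{-2}\le1+4(1-\rho^2)$. Hence
$$\begin{aligned}\frac12\int\psi^2(|\nabla u|^2-|\nabla\rho|^2)&\ge\int\Big(\psi k\cdot Y-\frac{|Y|^2}{2\bar\rho^2}\Big)\\&\ge\int\big(2\psi y\,T(\psi k)-\psi^2y\big)d\nu-2\int(1-\rho^2)|Y|^2 .\end{aligned} \tag{4.3}$$

We first replace $T(\psi k)$ by $\psi X$. The difference is at most $Cr^2[\,|k|\,]_{x,r}$. We use Young's inequality, noting that the conjugate exponent of $p$ exceeds $2$. The resulting error is at most
$$\int r\psi^2y\,d\nu+C\int_0^{r_0}r^{1-p}r^{2p}\|k\|_p^p\frac{dr}{r^3}\le\int r\psi^2y\,d\nu+C\|j(u)\|_p^p . \tag{4.4}$$

Next, $|Y(z)|\le2\int[\,|\psi|y\,]_{z,r}\,r^{-2}dr$. Since $\int_{K\varepsilon}^{r_0}(\varepsilon/r)^{1/2}dr/r\le1$, the Cauchy–Schwarz inequality gives
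$$|Y(z)|^2\le4\int_{K\varepsilon}^{r_0}(r/\varepsilon)^{1/2}\,[\psi^2y]_{z,r}\,\frac{dr}{r^3}.$$
We also have $[1-\rho^2]_{x,r}\le(\varepsilon^2Q/r)^{1/2}$. By Fubini's theorem,
$$\begin{aligned}2\int(1-\rho^2)|Y|^2&\le C\int\psi^2y\,(\varepsilon Q)^{1/2}d\nu\\&\le\int(\varepsilon/r)^{1/2}\psi^2y\,d\nu+C\int\psi^2(\varepsilon r)^{1/2}Q\,d\nu .\end{aligned} \tag{4.5}$$
Combining (4.2)–(4.5) and using $\varepsilon\le(\varepsilon r)^{1/2}$, we arrive at
$$\frac12\int\psi^2(|\nabla u|^2-|\nabla\rho|^2)\ge\int(1-\lambda)\psi^2X\,d\nu-C\|j(u)\|_p^p-C\int\psi^2(\varepsilon r)^{1/2}Q\,d\nu . \tag{4.6}$$

**Step 4.** *Conclusion.* If $|x-z|=r$, then $\psi(x)^2\le2\psi(z)^2+Cr^2$. So the last integral in (4.6), with its constant, is at most
$$CK^{-1/2}\int\psi^2e+C\varepsilon^{1/2}\int e .$$
We fix $K$ so that $CK^{-1/2}\le\min(\frac12,\frac14\kappa_0^2)$. The first term is then absorbed by $\frac12|\nabla\rho|^2$ and the potential term of $\mathcal F_\varepsilon$.

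Let $\mathcal I=\frac12\int\psi^2\operatorname{curl}k$, in the sense of distributions. Then $|\mathcal I|\le C\|k\|_1$. Since $\psi^2\in C^2$,
$$\int\psi^2X\,dx=\frac1{2\pi}\int(\psi^2*\mathbf 1_{B_r})\operatorname{curl}k=r^2\big(\mathcal I+O(r\|k\|_1)\big).$$
Therefore $\int(1-\lambda)\psi^2X\,d\nu=|\log\varepsilon|\,\mathcal I+O(\|k\|_1)$. Finally, $\|k\|_1\le C(1+\|j(u)\|_p^p)$ and
$$\Big|\mathcal I-\int\psi^2J(u)\Big|\le C\int(1-\rho^2)|\nabla u|\le C\varepsilon E_\varepsilon(u,\mathbb D).$$
The proposition follows. ∎

### 4.2. The sharp lower bound

**Proposition 4.2.** *Let $\psi\in C_c^\infty(\mathbb D)$ and $\phi=\psi^2$. Assume that $|u_\varepsilon|\le1$, that $E_\varepsilon(u_\varepsilon,\mathbb D)\le C|\log\varepsilon|$, and that*
$$j(u_\varepsilon)\to j_*=\sum_ad_a\nabla^\perp\log|x-a|+\nabla h\quad\text{in }L^p(\mathbb D).$$
*Here the sum is finite, the $d_a$ are positive integers, and $h$ is smooth. If $d_a\ge2$ for some $a$ with $\phi(a)>0$, then $\mathcal F_\varepsilon(u_\varepsilon,\phi)\to+\infty$. Otherwise*
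$$\liminf_{\varepsilon\to0}\mathcal F_\varepsilon(u_\varepsilon,\phi)\ge\mathcal R(j_*)+\sum_a\phi(a)\big(\gamma+\pi\log\kappa(a)\big),$$
*where*
$$\mathcal R(j_*)=\lim_{r\to0}\Big(\frac12\int_{\mathbb D\setminus\bigcup_aB_r(a)}\phi|j_*|^2+\pi\sum_a\phi(a)\log r\Big).$$

*Proof.* Pass to a subsequence realizing the lower limit. We may assume that the integers of Theorem B(a) are constant and that the points $x_i^\varepsilon$ converge. Let $\mathcal B$ be the finite set of points of $\operatorname{supp}\psi$ which are either such a limit or one of the points $a$.

**Step 1.** *Flattening the weight.* Fix a cutoff $0\le\chi\le1$ equal to $1$ on $B_1$ and supported in $B_2$. For $b\in\mathcal B$ and small $r$, let $\chi_b=\chi((\cdot-b)/r)$. Set $c_b=0$ if $\phi(b)=0$, and $c_b=\phi(b)-(1+2\|\nabla\phi\|_\infty)r$ otherwise. Define
$$\phi_r=\phi-\sum_b\chi_b^2(\phi-c_b).$$
Then $\phi_r\ge0$, $\phi_r=c_b$ on $B_r(b)$, and $0\le\phi-\phi_r\le Cr$.

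We can write $\chi_b^2(\phi-c_b)=r\psi_b^2$. Here $\psi_b=\chi_b\psi/\sqrt r$ in the first case, and $\psi_b=\chi_b\sqrt{(\phi-c_b)/r}$ in the second. In both cases $|\nabla^i\psi_b|\le Cr^{-i}$ for $0\le i\le2$. Proposition 4.1, rescaled to $B_{4r}(b)$, gives
$$\liminf_{\varepsilon\to0}\mathcal F_\varepsilon(u_\varepsilon,\psi_b^2)\ge-|\log4r|\lim_{\varepsilon\to0}\Big|\int\psi_b^2J(u_\varepsilon)\Big|-C\Big(1+r^{p-2}\int_{B_{4r}(b)}|j_*|^p\Big).$$
The right-hand side is at least $-C|\log r|$. Hence
$$\liminf\mathcal F_\varepsilon(u_\varepsilon,\phi)\ge\liminf\mathcal F_\varepsilon(u_\varepsilon,\phi_r)-Cr|\log r| .$$

**Step 2.** *The flattened weight.* Since $\phi_r$ is constant near the limit of each $x_i^\varepsilon$, Theorem B(a) gives
$$\int\phi_rJ(u_\varepsilon)=\pi\sum_ad_a\phi_r(a)+O(|\log\varepsilon|^{-2}).$$
In each ball $B_r(a)$ with $\phi(a)>0$, apply Theorem B(b) with parameter $\varepsilon/\min_{B_r(a)}\kappa$. Outside the balls, use $|\nabla u_\varepsilon|\ge|j(u_\varepsilon)|$ and Fatou's lemma. If one of these degrees is at least $2$, the limit is $+\infty$. Otherwise
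$$\liminf\mathcal F_\varepsilon(u_\varepsilon,\phi_r)\ge\sum_a\phi_r(a)\Big(\gamma+\pi\log\big(r\min_{B_r(a)}\kappa\big)\Big)+\frac12\int_{\mathbb D\setminus\bigcup_aB_r(a)}\phi_r|j_*|^2 .$$
Replacing $\phi_r$ by $\phi$ on the right costs $O(r|\log r|)$. We conclude by letting $r\to0$. The limit defining $\mathcal R$ exists, because $\phi|j_*|^2=\phi(a)|x-a|^{-2}+O(|x-a|^{-1})$ near each $a$. ∎

## 5. Compactness and main lower bound

*Proof of Theorem 1.2(i).* We pass to subsequences without relabeling.

**Step 1.** *The limiting divisor.* Replacing $u_\varepsilon$ by $u_\varepsilon/\max(1,|u_\varepsilon|)$ does not increase the energy. It changes $u_\varepsilon$ by $o(1)$ in $L^2$, and $j(u_\varepsilon)$ by $O(\varepsilon|\log\varepsilon|)$ in $L^1$. So we may assume that $|u_\varepsilon|\le1$.

The cycle $S$ of Theorem A has mass at most $V$, and $S(\Omega)=V$ by (1.1). Equality holds in Wirtinger's inequality, so the tangent planes of $S$ are complex and positively oriented. By King's theorem [Ki], such an integer rectifiable cycle is an effective divisor $Z$. Choose an admissible section $s$ with divisor $Z$ and harmonic form $\eta$, and let $v=\log|s|$. We denote by $W_0(s)$ the sum of the first two terms of (1.2).

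**Step 2.** *Removing the closed part of the current.* Let $\beta_\varepsilon$ be the $L^2$ projection of $j(u_\varepsilon)$ onto closed forms. Let $\tilde E_\varepsilon$ be the energy of $u_\varepsilon$ for the connection $D-i\beta_\varepsilon$. Its current for this connection is $\tilde j_\varepsilon=j(u_\varepsilon)-|u_\varepsilon|^2\beta_\varepsilon$. Expanding the square gives
$$E_\varepsilon(u_\varepsilon)\ge\tilde E_\varepsilon+\tfrac12\|\beta_\varepsilon\|_2^2 . \tag{5.1}$$

The form $j(u_\varepsilon)-\beta_\varepsilon$ is coexact, and its differential tends to $dd^cv$ in $W^{-1,p}$. By elliptic estimates, it tends in $L^p$ to the coexact form $d^cv$. Also, $(1-|u_\varepsilon|^2)\beta_\varepsilon\to0$ in $L^p$ by Hölder's inequality and the energy bound. Thus
$$\tilde j_\varepsilon\to d^cv\quad\text{in }L^p(M). \tag{5.2}$$
We will prove that
$$\liminf\big(\tilde E_\varepsilon-\pi V|\log\varepsilon|\big)\ge W_0(s)+\gamma V. \tag{5.3}$$

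**Step 3.** *Distributing the energy among the slices.* In each chart $U_\alpha$, write $\beta_\varepsilon=d\theta_\varepsilon$. Choose a smooth unitary frame, in which $D=d-iA$ with $dA=\Theta$. In this frame $u_\varepsilon^\alpha=e^{-i\theta_\varepsilon}u_\varepsilon$ is a complex-valued $H^1$ map. Its Euclidean current is
$$j(u^\alpha_\varepsilon)=\tilde j_\varepsilon+|u_\varepsilon|^2A\ \longrightarrow\ j_*:=d^cv+A\quad\text{in }L^p(U_\alpha).$$
We have $d\tilde j_\varepsilon+\Theta=2J(u_\varepsilon^\alpha)+d((1-|u_\varepsilon|^2)A)$. Lemma 2.1 and an integration by parts give
$$\pi V=\frac12\int_M(d\tilde j_\varepsilon+\Theta)\wedge\Omega=\sum_\alpha\int\phi_\alpha J(u^\alpha_\varepsilon)\wedge\Omega_\alpha+O(\varepsilon|\log\varepsilon|^{1/2}).$$

It remains to share out the potential term. Let $\partial_1s$ be the derivative $(D-i\eta)s$ in the direction $\operatorname{Re}z_1$. Choose $K$ with $\sum\phi_\alpha dx\le K\,\mathrm{vol}$. For $\tau>0$, set
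$$\kappa_\alpha^2=\frac{|\partial_1s|^2+\tau}{|\partial s|^2+K\tau}. \tag{5.4}$$
By (2.2), $\sum\phi_\alpha\kappa_\alpha^2dx\le\mathrm{vol}$. Let $\mathcal F^\alpha_\varepsilon(z')$ denote $\mathcal F_\varepsilon(u_\varepsilon^\alpha,\phi_\alpha)$ on the slice $\mathbb D\times\{z'\}$, with $\kappa=\kappa_\alpha$. Using (2.2) again, and passing to the limit in the terms that contain $A$, we obtain
$$\tilde E_\varepsilon-\pi V|\log\varepsilon|\ge\sum_\alpha\Big(\int_{U'_\alpha}\mathcal F_\varepsilon^\alpha\,dz'+\int\phi_\alpha\big(\tfrac12|A_\alpha|^2-A_\alpha\cdot(j_*)_\alpha\big)dx\Big)+o(1). \tag{5.5}$$

**Step 4.** *Fatou's lemma.* By Sard's theorem, almost every slice meets the support of $Z$ transversally, in finitely many regular points $a$. On such a slice $j_*$ has the form required in Proposition 4.2, and $d_a$ is the multiplicity of $Z$ at $a$.

Let $P_\varepsilon(z')$ be the $p$-th power of the $L^p$ norm of $j(u^\alpha_\varepsilon)_\alpha$ on the slice. Let $N_\varepsilon(z')$ be the planar energy of $u_\varepsilon^\alpha$ on the slice, divided by $|\log\varepsilon|$. Then $N_\varepsilon$ is bounded in $L^1(U_\alpha')$. Along a subsequence, the currents converge in $L^p$ on almost every slice, and $P_\varepsilon$ converges almost everywhere and in $L^1(U_\alpha')$.

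Fix $\delta>0$. By Proposition 4.1, for small $\varepsilon$ and almost every $z'$,
$$\mathcal F_\varepsilon^\alpha+C(1+P_\varepsilon)+\delta N_\varepsilon\ge\tfrac\delta2N_\varepsilon\ge0 .$$
If the left-hand side stays bounded along a subsequence at some $z'$, then so does $N_\varepsilon(z')$, and Proposition 4.2 applies. We apply Fatou's lemma to the left-hand side and then let $\delta\to0$. This shows that $\liminf\int\mathcal F^\alpha_\varepsilon\,dz'$ is at least the integral over $z'$ of the lower bound in Proposition 4.2. It also shows that each of these integrals is bounded below as $\varepsilon\to0$.

Suppose that $Z$ has a multiple component $Z'$. Then $\int_{Z'}\phi_\alpha\Omega_\alpha>0$ for some $\alpha$. The lower bound is then $+\infty$ on a set of slices of positive measure, contrary to the energy bound. So $Z$ is reduced.

**Step 5.** *Summation.* On each slice, the terms containing $A$ in (5.5) change $\mathcal R(j_*)$ into $\mathcal R(d^cv)$. Near a zero $a$,
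$$v=\log|x-a|+\log|\partial_1s(a)|+O(|x-a|).$$
Green's formula and (2.1) give, on the slice,
$$\mathcal R(d^cv)=-\pi\sum_a\phi_\alpha(a)\log|\partial_1s(a)|-\frac12\int v\,d\phi_\alpha\wedge d^cv+\frac12\int v\,\phi_\alpha\Theta .$$
By (5.4), $\kappa_\alpha/|\partial_1s|\ge(|\partial s|^2+K\tau)^{-1/2}$. Since $v\,dv\in L^1(M)$, we may integrate in $z'$. The left-hand side of (5.3) is therefore at least
$$\sum_\alpha\Big[\int_Z\Big(\gamma-\frac\pi2\log(|\partial s|^2+K\tau)\Big)\phi_\alpha\Omega_\alpha-\frac12\int_Mv\,d\phi_\alpha\wedge d^cv\wedge\Omega_\alpha+\frac12\int_Mv\,\Theta\wedge\phi_\alpha\Omega_\alpha\Big].$$
The middle terms cancel by (2.2). The others add up to
$$\gamma V-\frac\pi2\int_Z\log(|\partial s|^2+K\tau)+\frac12\int_Mv\,\Lambda\Theta .$$
Letting $\tau\to0$ proves (5.3), by monotone convergence.

**Step 6.** *Convergence of the sections.* By (5.1) and (5.3), $\beta_\varepsilon$ is bounded in $L^2$. It converges weakly to a closed form $\beta=\eta'+d\theta$, with $\eta'$ harmonic and $\theta\in H^1$.

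Let $\bar u_\varepsilon=u_\varepsilon/\max(|u_\varepsilon|,\frac12)$. Then
$$|D\bar u_\varepsilon|\le4|j(u_\varepsilon)|+2|Du_\varepsilon|\,\mathbf 1_{\{|u_\varepsilon|\le1/2\}} .$$
The last set has measure $O(\varepsilon^2|\log\varepsilon|)$, so $\bar u_\varepsilon$ is bounded in $W^{1,p}$. Moreover, $\bar u_\varepsilon-u_\varepsilon\to0$ in $L^2$ and $j(\bar u_\varepsilon)-j(u_\varepsilon)\to0$ in $L^1$. Thus $u_\varepsilon$ converges in $L^2$ to a unit section $u_*\in W^{1,p}$ with $j(u_*)=d^cv+\beta$.

Write $u_*=\zeta e^{i\theta}s/|s|$, with $\zeta\in W^{1,p}(M,S^1)$. By (2.1), $d\zeta=i(\eta'-\eta)\zeta$, so $\zeta$ is smooth. The section $s'=\zeta s$ is admissible with harmonic form $\eta'$, and $W_0(s')=W_0(s)$. Since $\|\beta\|_2^2=\|\eta'\|_2^2+\|d\theta\|_2^2$, the inequalities (5.1) and (5.3) give (1.4) for $s'$ and $\theta$. ∎

*End of the proof of Theorem 1.2.* The right-hand side of (1.4) is determined by the limit in (1.3). Part (ii) therefore follows from (i) and Proposition 6.1 below.

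If the class contains a reduced divisor, then by (ii) the minimizers of $E_\varepsilon$ satisfy the hypothesis of (i). We compare (1.4) with (ii), applied to an arbitrary admissible section with reduced divisor. This shows that $\theta$ is constant, that $s$ minimizes $W$, and that the expansion holds. If the class contains no reduced divisor, then no sequence satisfies the hypothesis of (i). This proves (iii). ∎

## 6. Upper bound

**Proposition 6.1.** *Let $s$ be admissible with reduced divisor $Z$, and let $\theta\in H^1(M,\mathbb R)$. Then $W(s)<\infty$, and there are sections satisfying (1.3) such that*
$$\limsup_{\varepsilon\to0}\big(E_\varepsilon(u_\varepsilon)-\pi V|\log\varepsilon|\big)\le W(s)+\frac12\int_M|d\theta|^2+\gamma V .$$

### 6.1. Integrability near the singular set

Let $v=\log|s|$ and $\ell=\frac12\log(|s|^2+|\partial s|^2)$. The function $\ell$ is smooth outside $\operatorname{Sing}Z$, and it equals $\log|\partial s|$ on $Z$.

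**Lemma 6.2.** *The functions $|d\ell|^2$ and $|d\ell|\,|dv|$ are integrable on $M$. The function $\ell$ is integrable on $M$ and on $Z$.*

*Proof.* Let $f$ be a local equation of $Z$. Then $e^\ell$ is a smooth Hermitian norm of the vector $(f,\partial_1f,\dots,\partial_mf)$. By Hironaka's theorem (see [BM] for the analytic case), there is a modification $\mu:\tilde M\to M$ on which $f$ and the ideal $(f,\partial_1f,\dots,\partial_mf)$ become monomial. In local coordinates $y$, up to smooth functions,
$$v\circ\mu=\sum a_i\log|y_i|,\qquad\ell\circ\mu=\sum b_i\log|y_i| .$$
This gives the integrability of $\ell$, since $b_i=0$ on the strict transform of $Z$.

If $b_i\ne0$, then $\mu$ maps $\{y_i=0\}$ into $\operatorname{Sing}Z$, whose complex dimension is at most $m-2$. The smooth nonnegative form $i\,dy_i\wedge d\bar y_i\wedge\mu^*\Omega$ then vanishes on $\{y_i=0\}$, so it is $O(|y_i|^2)$. For any function $h$, we have $|dh|^2\mathrm{vol}=dh\wedge d^ch\wedge\Omega$. With $dy$ the Lebesgue measure, it follows that
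$$\mu^*(|d\ell|^2\mathrm{vol})\le C\,dy,\qquad\mu^*(|dv|^2\mathrm{vol})\le C\sum|y_i|^{-2}dy .$$
Hence $\mu^*(|d\ell||dv|\,\mathrm{vol})\le C\sum|y_i|^{-1}dy$, which is integrable. ∎

### 6.2. The test configuration

Fix $\delta>0$, and take $R,F,G$ from Theorem B(c). We define
$$t=\frac{e^{v-\ell}}\varepsilon,\qquad u_\varepsilon=F(t)\frac s{|s|}.$$
As $\varepsilon\to0$, the sets $\{t\le R\}$ decrease to the null set $Z$. Hence $u_\varepsilon\to s/|s|$ in $L^2$, and $j(u_\varepsilon)=F(t)^2(d^cv+\eta)\to d^cv+\eta$ in $L^1$.

By (2.1), we have the exact identity
$$\varepsilon^{-2}=t^2(1+|dv|^2). \tag{6.1}$$
Since $d(F(t))=tF'(t)(dv-d\ell)$, the energy density of $u_\varepsilon$ equals
$$\tfrac12G(t)|dv|^2+F^2\,\eta\cdot d^cv+\tfrac12F^2|\eta|^2+O\big(1+|d\ell||dv|+|d\ell|^2\big)\mathbf 1_{\{t\le R\}} .$$
The first term is bounded for fixed $\varepsilon$, by (6.1) and $G(t)\le Ct^2$. Thus $u_\varepsilon$ is bounded, is locally Lipschitz outside $\operatorname{Sing}Z$, and has square integrable derivative. Since $\operatorname{Sing}Z$ has real codimension at least four, $u_\varepsilon\in H^1$.

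We have $\int\eta\cdot d^cv=0$. Lemma 6.2 and dominated convergence give
$$E_\varepsilon(u_\varepsilon)=\frac12\int_MG(t)|dv|^2+\frac12\int_M|\eta|^2+o(1). \tag{6.2}$$

### 6.3. Computation of the energy

Let $H(t)=\int_0^tG(t')\,dt'/t'$ and $h=H(t)+\ell$. Then $h=\ell$ on $Z$, and
$$dv\cdot dh=G(t)|dv|^2+(1-G(t))\,dv\cdot d\ell .$$
Both terms are integrable. The integral of the second tends to $0$, because $G=1$ for $t>R$.

Since $t\le1/\varepsilon$, the function $h$ tends to $-\infty$ at $\operatorname{Sing}Z$. So $\max(h,-k)$ is Lipschitz on $M$ for every $k$. We use it as a test function in the trace of the last identity of (2.1), and let $k\to\infty$. This yields
$$\int_MG(t)|dv|^2=-2\pi\int_Z\log|\partial s|+\int_Mh\,\Lambda\Theta+o(1). \tag{6.3}$$

On $\{t\ge R\}$, we have $h=v+|\log\varepsilon|+H(R)-\log R$. On $\{t<R\}$, the two sides differ by at most $C+|v-\ell|$, which is integrable. By (1.1),
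$$\int_Mh\,\Lambda\Theta=\int_Mv\,\Lambda\Theta+2\pi V\big(|\log\varepsilon|+H(R)-\log R\big)+o(1).$$
Theorem B(c) states that $\pi(H(R)-\log R)\le\gamma+\delta$. With (6.2) and (6.3), we conclude that
$$E_\varepsilon(u_\varepsilon)\le\pi V|\log\varepsilon|+W(s)+(\gamma+\delta)V+o(1).$$

Finally, let $\theta$ be smooth. Since $d^cv+\eta$ is coclosed,
$$E_\varepsilon(e^{i\theta}u_\varepsilon)-E_\varepsilon(u_\varepsilon)=\int_M\Big(j(u_\varepsilon)\cdot d\theta+\frac12|u_\varepsilon|^2|d\theta|^2\Big)\longrightarrow\frac12\int_M|d\theta|^2 .$$
We approximate a general $\theta$ in $H^1$, let $\delta\to0$, and use a diagonal argument. This proves Proposition 6.1. ∎
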